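\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand*{\cotimes}{\hat{\otimes}}
\newcommand*{\C}{\mathcal{C}}
\newcommand*{\ab}{\mathrm{ab}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\co}{co}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[$K$-theory and local cyclic homology]{The Chern-Connes character on the $K$-theory of $C^*$-algebras is neither injective nor surjective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable $C^*$-algebra with a $K$-theory class of infinite order whose Chern-Connes character in local cyclic homology vanishes. We also construct a separable $C^*$-algebra whose local cyclic homology is not spanned by the characters of $K$-theory classes. Both algebras are residually finite dimensional. The same construction shows that local cyclic homology of $C^*$-algebras is not half exact, does not commute with inductive limits, and does not receive a character from $E$-theory.
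\end{abstract}

\maketitle

\section{Introduction}

For a compact space the Chern character identifies complexified $K$-theory with cohomology. Connes introduced cyclic homology as the target of such a character for noncommutative algebras \cite{Connes}, but the periodic theory degenerates on $C^*$-algebras. This defect is repaired by local cyclic homology, which is due to Puschnigg \cite{Pu1}. It was recast in terms of bornologies by Meyer \cite{Meyer} and extended to actions of totally disconnected groups by Voigt \cite{Voigt}. The main feature of the theory is a multiplicative Chern-Connes character defined on all of $KK$-theory. In particular, every separable $C^*$-algebra $A$ comes with a map
\begin{equation}\label{chern}
\ch: K_*(A) \otimes \mathbb{C} \rightarrow HL_*(A).
\end{equation}

How much of $K$-theory the character detects is a basic question of the subject, see \cite[Section 13]{Voigt} and \cite[Section 1]{Pu2}. The map \eqref{chern} is an isomorphism if $A$ is $KK$-equivalent to a commutative $C^*$-algebra \cite{Pu1}, \cite{Meyer}. Datta and Mukherjee have recently proved an analogue for a bootstrap class of bornological algebras \cite{DM}. In the other direction, Puschnigg showed that the \emph{bivariant} character is not rationally injective on $KK(C^*_r\Gamma, C^*_r\Gamma)$ if $\Gamma$ is an infinite hyperbolic group with property (T) \cite{Pu2}. His element of the kernel acts as zero on $K$-theory. To our knowledge it has remained open whether \eqref{chern} is always an isomorphism, and even whether it is always injective.

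In this paper we answer both questions in the negative. Theorem \ref{main} provides a separable $C^*$-algebra with a $K$-theory class of infinite order and vanishing character. It also provides a separable $C^*$-algebra with zero $K$-theory whose local cyclic homology has uncountable dimension. Moreover, we find an extension of separable $C^*$-algebras on which local cyclic homology is not half exact. Hence the splitting hypothesis in the excision theorem cannot be dropped for $C^*$-algebras, and the character does not extend to $E$-theory.

All examples come from one fact about a product $\prod_k M_{d_k}(\mathbb{C})$ of matrix algebras. A local cyclic chain has to be supported on a compact set, with a growth condition in the degree. We construct a single compact set which supports, with uniform growth, a cycle representing the minimal projection of each factor. These cycles can then be summed with complex coefficients, an operation that has no counterpart in $K$-theory.

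The construction draws on several earlier ideas. The projections we use are those with which Wassermann constructed non-exact $C^*$-algebras from groups with property (T) \cite{Wassermann}. We approximate them by products of averages over the root subgroups of $SL_3$. These products, and the way their parameters are moved, are taken from the work of Oppenheim \cite{Oppenheim} and de Laat and de la Salle \cite{dLdlS}. Fourier estimates of a related kind go back to Lafforgue \cite{Lafforgue}. We observe that each move can be carried out inside cosets of a finite abelian subgroup. This gives convergence in a projective tensor norm, by a telescoping argument of the type used by Enflo \cite{Enflo} and Szankowski \cite{Szankowski} to disprove the approximation property. The second main step passes from this estimate to tensor powers of arbitrary length.

Two by-products concern the Banach space structure of $C^*$-algebras: a separable $C^*$-algebra with an uncomplemented ideal, and a reduced group $C^*$-algebra without Grothendieck's approximation property. We do not know an earlier reference for either. Our method depends on the failure of the approximation property, and it leaves open whether \eqref{chern} is an isomorphism for all nuclear $C^*$-algebras.

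The paper is structured as follows. Section \ref{seclocal} describes local cyclic homology by an explicit complex and lists the known results that we use. Section \ref{secroots} contains the estimates for averages over root subgroups. In section \ref{secexp} we use them to expand a sequence of projections, and in section \ref{secpowers} we treat the tensor powers of these projections. The cycles are constructed in section \ref{seccycles}. Section \ref{secchern} contains the main theorem and its consequences.

All algebras are complex, and Banach algebras carry the precompact bornology. We write $\cotimes$ for the completed projective tensor product, $M_d$ for $M_d(\mathbb{C})$, and $\Tr$ for the unnormalized trace. The factors of a simple tensor are called its legs.

\section{Local cyclic homology of Banach algebras}\label{seclocal}

In this section we fix a concrete model for $HL_*(A) = HL_*(\mathbb{C},A)$. We begin with the results that will be quoted. The first two are the case of the trivial group in \cite[Sections 7 and 13]{Voigt}, and the third is contained in \cite{Pu1} and \cite[Chapter 7]{Meyer}.

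\begin{theorem}\label{known}
The following holds for separable $C^*$-algebras.
\begin{itemize}
\item[a)] Bivariant local cyclic homology is homotopy invariant and stable. It has six-term exact sequences for extensions with a bounded linear splitting.
\item[b)] There are additive maps $\ch: KK_*(A,B) \rightarrow HL_*(A,B)$ which carry Kasparov products to composition products and the class of a $*$-homomorphism to its class in $HL_0$.
\item[c)] The map \eqref{chern} is an isomorphism if $A$ is $KK$-equivalent to a commutative $C^*$-algebra.
\end{itemize}
\end{theorem}

For a bounded subset $T$ of a Banach space let $\co(T)$ be the set of all sums $\sum_{i=1}^\infty \lambda_i x_i$ with $x_i \in T$ and $\sum |\lambda_i| \leq 1$. We write $S^{\otimes n}$ for the set of simple tensors with $n$ legs in $S$. If $S$ is a compact disk in a Banach space $A$, then $A_S$ denotes the Banach space with unit ball $S$.

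\begin{lemma}\label{enlarge}
Let $A$ be a Banach space. For $j \in \mathbb{N}$ let $S_j \subset A$ be a compact disk and let $z_j \in A_{S_j}^{\cotimes n_j}$ have image zero in $A^{\cotimes n_j}$. Then there is a compact disk $S$ absorbing all $S_j$ such that each $z_j$ has image zero in $A_S^{\cotimes n_j}$.
\end{lemma}

\proof Countably many compact disks are absorbed by a single one, as one sees by shrinking them. Hence it suffices to treat one element $z \in A_{S_1}^{\cotimes n}$. Choose algebraic tensors $w_m$ converging to $z$ such that $w_m$ has norm less than $m^{-n-1}$ in $A^{\cotimes n}$. Then $m w_m$ is a finite absolutely convex combination of tensors with legs in a finite set $F_m$ of vectors of norm at most $1/m$. The closed disk $S$ generated by $S_1$ and all $F_m$ is compact, and $w_m \rightarrow 0$ in $A_S^{\cotimes n}$. \qed

Let $A$ be a Banach algebra. The completed differential forms over $A$ are $\Omega^0(A) = A$ and $\Omega^n(A) = A^{\cotimes (n+1)} \oplus A^{\cotimes n}$ for $n > 0$.

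\begin{definition}
The complex $\C(A)$ consists of all sequences $\omega = (\omega_n)_{n \geq 0}$ with $\omega_n \in \Omega^n(A)$ for which there is a compact set $S \subset A$ with the following property: for all $n$, each component of $\omega_n$ lies in
$$
\lfloor n/2 \rfloor !\, \co(S^{\otimes m}),
$$
where $m$ is its number of legs. The boundary operator is $B + b$.
\end{definition}

Constant factors and factors of exponential growth in $n$ can be absorbed by rescaling $S$.

\begin{prop}\label{model}
For every Banach algebra $A$ the homology of $\C(A)$ is naturally isomorphic to $HL_*(A)$.
\end{prop}

\proof By \cite[Sections 6 and 8]{Voigt}, $HL_*(A)$ is the homology of the derived completion of the $(B+b)$-complex of algebraic forms with the transposed analytic bornology. The derived completion is the homotopy colimit of the completions along small disks. Its homology is therefore the homology of the vector space direct limit of these completions.

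A cofinal family of completions is indexed by the compact disks $S \subset A$. The one belonging to $S$ consists of the sequences of completed forms over $A_S$ with $\sum_n \|\omega_n\| / \lfloor n/2 \rfloor ! < \infty$. The direct limit of these spaces maps onto $\C(A)$, and this map is injective by lemma \ref{enlarge}. \qed

For Banach spaces $E$ and $E'$ we define a product
$$
\odot: (E \otimes M_d) \times (E' \otimes M_d) \rightarrow (E \cotimes E') \otimes M_d, \qquad
(x \otimes y) \odot (x' \otimes y') = x \otimes x' \otimes yy'.
$$
Let $F$ be a finite dimensional algebra and let $\rho: F \rightarrow A \otimes M_d$ be a homomorphism. The maps
$$
a_1 \otimes \cdots \otimes a_n \mapsto (\id \otimes \Tr)(\rho(a_1) \odot \cdots \odot \rho(a_n))
$$
commute with cyclic permutations and with multiplication of adjacent legs. Hence they define a chain map $\rho_\natural: \C(F) \rightarrow \C(A)$.

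An idempotent $p \in A \otimes M_d$ is such a homomorphism with $F = \mathbb{C}$. We denote by $\gamma(p) \in \C(A)$ the image of the standard cycle
$$
e + \sum_{n \geq 1} (-1)^n \frac{(2n)!}{n!} \Bigl(e - \frac{1}{2}\Bigr)(de)^{2n},
$$
where $e$ is the unit of $\mathbb{C}$. In terms of the tensors
$$
c_n(p) = (\id \otimes \Tr)(p^{\odot n})
$$
its nonzero components are
\begin{equation}\label{gamma}
\gamma(p)_0 = c_1(p), \qquad \gamma(p)_{2n} = (-1)^n \frac{(2n)!}{n!} \Bigl(c_{2n+1}(p), -\frac{1}{2} c_{2n}(p)\Bigr).
\end{equation}
Finally, a bounded trace $\tau$ on $A$ defines a functional $[\omega] \mapsto \tau(\omega_0)$ on $HL_0(A)$, because it vanishes on $b(\Omega^1(A))$.

\section{Averages over root subgroups}\label{secroots}

In this section we estimate certain probability measures on $SL_3$ in a seminorm which is determined by finite abelian subgroups. Finitely supported measures on a group $G$ are regarded as elements of the group algebra $\mathbb{C}G$.

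\begin{definition}\label{defab}
Let $\|\cdot\|_{\ab}$ be the largest seminorm on $\mathbb{C}G$ which is invariant under left and right translations and satisfies
$$
\|f\|_{\ab} \leq \max_{\chi \in \hat{H}} |\chi(f)|
$$
whenever $f$ is supported on a finite abelian subgroup $H \subset G$.
\end{definition}

Every seminorm with these two properties is dominated by the $\ell^1$-norm, so there is a largest one. Multiplication by a probability measure on either side does not increase $\|\cdot\|_{\ab}$. We have $\|\pi(f)\| \leq \|f\|_{\ab}$ for every unitary representation $\pi$.

Let $R$ be a commutative unital ring of characteristic $2$. We list the elementary matrices in $SL_3(R)$ in the cyclic order
$$
x_1 = E_{12}, \quad x_2 = E_{13}, \quad x_3 = E_{23}, \quad x_4 = E_{21}, \quad x_5 = E_{31}, \quad x_6 = E_{32}
$$
and read indices modulo $6$. Then $x_i(r)$ commutes with $x_{i \pm 1}(s)$, and the commutator of $x_{i-1}(r)$ and $x_{i+1}(s)$ is $x_i(rs)$. For a finite additive subgroup $P \subset R$ let $x_i[P]$ be the uniform probability measure on $x_i(P)$. If $PQ \subset Z$ then
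\begin{equation}\label{reverse}
x_{i-1}[P]\, x_i[Z]\, x_{i+1}[Q] = x_{i+1}[Q]\, x_i[Z]\, x_{i-1}[P],
\end{equation}
since both sides are the uniform measure on the same finite subgroup.

\begin{lemma}\label{gauss}
Let $z = x_i$ and let $x, y$ be $x_{i-1}, x_{i+1}$ in either order. Let $P, Q, F$ and $Z \subset Z'$ be finite additive subgroups of $R$. Assume that there are $u, v \in R$ such that $uF \subset P$, $vF \subset Q$ and
$$
Z' \subset Z + uvsF \qquad \text{for all nonzero } s \in F.
$$
Then
$$
\bigl\| x[P]\, z[Z]\, y[Q] - x[P]\, z[Z']\, y[Q] \bigr\|_{\ab} \leq |F|^{-1/2}.
$$
\end{lemma}

\proof Put $h(s) = x(us) y(vs)$ for $s \in F$. The commutator relation gives
$$
h(s) h(s') = h(s + s')\, z(uvss').
$$
This is symmetric in $s$ and $s'$, and $h(s)^4 = 1$. Hence the elements $h(s)$ and $z(Z')$ generate a finite abelian group $H$.

Let $\nu = |F|^{-1} \sum_{s \in F} h(s)$. Then $x[P]\,\nu\, y[Q] = x[P]\, y[Q]$, so the difference to be estimated is $x[P]\, f\, y[Q]$ with $f = \nu\, (z[Z] - z[Z'])$. It remains to bound $\chi(f)$ for $\chi \in \hat{H}$.

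This number is zero unless $\chi$ is trivial on $z(Z)$ and nontrivial on $z(Z')$, and in that case it equals $\chi(\nu)$. By our assumption, $s' \mapsto \chi(z(uvss'))$ is then a nontrivial character of $F$ for every $s \neq 0$. Therefore
\begin{align*}
|\chi(\nu)|^2 &= \frac{1}{|F|^2} \sum_{s,s'} \chi(h(s + s')) \overline{\chi(h(s'))} \\
&= \frac{1}{|F|^2} \sum_s \chi(h(s)) \sum_{s'} \chi(z(uvss')) = \frac{1}{|F|}
\end{align*}
as required. \qed

We apply the lemma first to $\Gamma = SL_3(\mathbb{F}_2[t])$. Let $R_n$ be the group of polynomials of degree at most $n$ and put $X_i(n) = x_i[R_n]$. We write
$$
W(n_1, \dots, n_6) = X_1(n_1) X_2(n_2) \cdots X_6(n_6), \qquad \mu_n = W(n, 2n, n, n, 2n, n).
$$

\begin{prop}\label{cauchy}
For $n \geq 2$ we have $\|\mu_{n+1} - \mu_n\|_{\ab} \leq (4n + 4)\, 2^{-(n-1)/2}$.
\end{prop}

\proof Assume that
\begin{equation}\label{range}
a, b \geq n, \qquad a + b \geq 3n, \qquad n \leq c \leq 2n + 1,
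\end{equation}
and put $m = n - 2$. Since $0 \leq c + 1 - m \leq (a - m) + (b - m)$, there are integers $0 \leq \alpha \leq a - m$ and $0 \leq \beta \leq b - m$ with $\alpha + \beta + m = c + 1$. For nonzero $s \in R_m$ the set $t^{\alpha + \beta} s R_m$ contains a polynomial of degree exactly $c + 1$. Thus lemma \ref{gauss} applies with $F = R_m$, $u = t^\alpha$, $v = t^\beta$, $Z = R_c$ and $Z' = R_{c+1}$.

Consequently, in any product of probability measures which contains the consecutive factors $X_{i \mp 1}(a) X_i(c) X_{i \pm 1}(b)$, we may replace $c$ by $c + 1$, or conversely, with an error of at most $2^{-(n-1)/2}$. We call this a move.

Starting from $\mu_n$, we change one parameter of $W$ at a time as follows.
$$
\begin{array}{cccccc|c}
n_1 & n_2 & n_3 & n_4 & n_5 & n_6 & \text{moves} \\ \hline
n & 2n & n & n & 2n & n & \\
n & 2n & 2n & n & 2n & n & n \\
n & 2n+2 & 2n & n & 2n & n & 2 \\
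n & 2n+2 & n+1 & n & 2n & n & n-1 \\
n & 2n+2 & n+1 & 2n & 2n & n & n \\
n & 2n+2 & n+1 & 2n & 2n+2 & n & 2 \\
n & 2n+2 & n+1 & n+1 & 2n+2 & n & n-1
\end{array}
$$
Condition \eqref{range} holds in every move. By \eqref{reverse} the last measure is equal to
$$
X_3(n+1)\, X_2(2n+2)\, X_1(n)\, X_6(n)\, X_5(2n+2)\, X_4(n+1).
$$
Two further moves replace $X_1(n)$ by $X_1(n+1)$ and $X_6(n)$ by $X_6(n+1)$. By \eqref{reverse} again, the result is $\mu_{n+1}$. We have used $4n + 4$ moves. \qed

Next we consider the finite groups $G_k = SL_3(\mathbb{F}_{2^k})$. Let $m_k$ be the uniform probability measure on $G_k$, and put $\nu_k = X_1 X_2 \cdots X_6$ where $X_i = x_i[\mathbb{F}_{2^k}]$.

\begin{prop}\label{finite}
There is an absolute constant $C$ such that $\|\nu_k - m_k\|_{\ab} \leq C 2^{-k/2}$ for all $k$.
\end{prop}

\proof We write $f \approx f'$ if $\|f - f'\|_{\ab}$ is at most an absolute constant times $2^{-k/2}$. Apply lemma \ref{gauss} with $Z = 0$, $u = v = 1$, and all other groups equal to $\mathbb{F}_{2^k}$. Together with \eqref{reverse} this gives
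$$
X_{i-1} X_{i+1} \approx X_{i-1} X_i X_{i+1} \approx X_{i+1} X_{i-1}.
$$
In particular $X_i X_j \approx X_j X_i$ unless $j = i + 3$.

We claim that $X_i \nu_k \approx \nu_k$ for $i \neq 4$. For $i = 1,2,3$ equality holds, because $X_1 X_2 X_3$ is the uniform measure on a subgroup. For $i = 5,6$ we delete the factor $X_{i-3}$ from $\nu_k$ using the relation above, move $X_i$ to the right until it is absorbed, and insert $X_{i-3}$ again.

It follows that $g \nu_k \approx \nu_k$ if $g = x_i(r)$ with $i \neq 4$. Each $x_4(r)$ is a commutator of two such elements. By Gaussian elimination, every $g \in G_k$ is therefore a product of a bounded number of them. Hence $g \nu_k \approx \nu_k$ uniformly in $g \in G_k$. Averaging over $g$ yields $m_k \approx \nu_k$. \qed

\section{Uniform expansions}\label{secexp}

In this section we translate the previous estimates into expansions for a sequence of projections over a product of matrix algebras.

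For each $k \geq 1$ choose an irreducible polynomial of degree $k$ over $\mathbb{F}_2$. It determines a quotient map $\Gamma \rightarrow G_k$. Let $\pi_k$ be the representation of $G_k$, and hence of $\Gamma$, on the functions with mean zero on the projective plane over $\mathbb{F}_{2^k}$. It is irreducible since the action is doubly transitive. We realize it by unitary matrices of size
$$
d_k = 4^k + 2^k.
$$
Let $M = \prod_k M_{d_k}$ be the $C^*$-algebra of bounded sequences, $U$ its closed unit ball, and $I = \bigoplus_k M_{d_k}$ the ideal of null sequences. We put $u_g = (\pi_k(g))_k \in M$ for $g \in \Gamma$. For $y \in M_d$ we write $\|y\|_1 = d^{-1} \Tr |y|$ for the \emph{normalized} trace norm and $\bar{y}$ for the entrywise complex conjugate.

Our basic objects are the projections
$$
p_k = \frac{1}{d_k} \sum_{i,j = 1}^{d_k} e_{ij} \otimes e_{ij} \in M_{d_k} \otimes M_{d_k} \subset M \otimes M_{d_k}.
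$$
As a matrix, $p_k$ projects onto the line spanned by $\sum_i e_i \otimes e_i$. For a unitary $v$ and a projection $P$ in $M_{d_k}$ we therefore have
\begin{equation}\label{relations}
(v \otimes \bar{v}) p_k = p_k, \qquad (\bar{P} \otimes 1) p_k = (1 \otimes P) p_k, \qquad p_k (\bar{P} \otimes 1) = p_k (1 \otimes P).
\end{equation}

\begin{definition}
A family in a Banach space $E$ is a sequence $z = (z_k)$ with $z_k \in E \otimes M_{d_k}$. A finite expansion of $z$ over a bounded set $T \subset E$ is a representation
$$
z_k = \sum_{i = 1}^m x_i \otimes y_{i,k} \qquad \text{for all } k
$$
with $x_i \in T$ and $y_i = (y_{i,k})_k \in M$. Its weight is $\sup_k \sum_i \|y_{i,k}\|_1$.

We let $|z|_T \in [0,\infty]$ be the infimum of $\sum_j \alpha_j$ over all ways of writing $z$ entrywise as a countable sum of families $z^j$, where $z^j$ has a finite expansion over $T$ of weight $\alpha_j$.
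\end{definition}

The essential point is that the vectors $x_i$ do not depend on $k$. The function $|\cdot|_T$ is homogeneous and countably subadditive. It does not increase if the last legs are multiplied on either side by an element of $U$, and in particular if some entries are replaced by zero. For families in $M$, the function $|\cdot|_U$ also does not increase if the first legs are multiplied by an element of $U$. If such a family has a single nonzero entry $\sum_i x_i \otimes y_i$, then $|z|_U \leq \sum_i \|x_i\| \|y_i\|_1$.

We write $p = (p_k)$. For $f \in \mathbb{C}\Gamma$ we define a family $\Delta(f)$ in $M$ by
$$
\Delta(f)_k = \sum_{g \in \Gamma} f(g)\, u_g \otimes \overline{\pi_k(g)}.
$$

\begin{lemma}\label{abbound}
We have $|\Delta(f)|_U \leq \|f\|_{\ab}$ for $f \in \mathbb{C}\Gamma$. Similarly, for $f \in \mathbb{C}G_k$ the norm of $(\pi_k \otimes \bar{\pi}_k)(f)$ in $M_{d_k} \cotimes (M_{d_k}, \|\cdot\|_1)$ is at most $\|f\|_{\ab}$.
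\end{lemma}

\proof The seminorm $f \mapsto |\Delta(f)|_U$ is invariant under translations. Assume that $f$ is supported on a finite abelian subgroup $H$. Write $\overline{\pi_k(g)} = \sum_{\chi \in \hat{H}} \chi(g) P_{\chi,k}$ for $g \in H$, with projections $P_{\chi,k}$ of sum $1$. Then
$$
\Delta(f)_k = \sum_{\chi \in \hat{H}} \Bigl( \sum_{g \in H} f(g) \chi(g) u_g \Bigr) \otimes P_{\chi,k}.
$$
The first legs have norm at most $\max_{\psi \in \hat{H}} |\psi(f)|$, and $\sum_\chi \|P_{\chi,k}\|_1 = 1$. Thus the seminorm has both properties in definition \ref{defab}. The same argument proves the second assertion. \qed

For a family $z$ let $z^{\geq k_0}$ be obtained by replacing the entries with $k < k_0$ by zero.

\begin{prop}\label{approx}
For every $\delta > 0$ there are a finitely supported probability measure $\mu$ on $\Gamma$ and $k_0 \in \mathbb{N}$ such that $|(p - \Delta(\mu))^{\geq k_0}|_U < \delta$.
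\end{prop}

\proof By proposition \ref{cauchy} and lemma \ref{abbound}, the families $\Delta(\mu_n)$ converge entrywise to a family $q$, and $|q - \Delta(\mu_n)|_U \rightarrow 0$.

We compute $q_k$. For $l \neq k$ and $n \geq k + l$ the group $R_n$ maps onto $\mathbb{F}_{2^l} \times \mathbb{F}_{2^k}$, by the Chinese remainder theorem. Hence the image of $\mu_n$ in $G_l \times G_k$ is $\nu_l \times \nu_k$. We obtain
$$
q_k = (\pi_k \otimes \bar{\pi}_k)(\nu_k) + a^{(k)} \otimes \overline{\pi_k(\nu_k)},
$$
where $a^{(k)} \in U$ has $l$-th entry $\pi_l(\nu_l)$ for $l \neq k$ and $k$-th entry zero.

By Schur orthogonality, $(\pi_k \otimes \bar{\pi}_k)(m_k) = p_k$ and $\pi_k(m_k) = 0$. Proposition \ref{finite} and lemma \ref{abbound} show that $q_k - p_k$ has norm at most $2C 2^{-k/2}$ in $M \cotimes (M_{d_k}, \|\cdot\|_1)$. Therefore
$$
|(q - p)^{\geq k_0}|_U \leq 2C \sum_{k \geq k_0} 2^{-k/2},
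$$
and it suffices to take $\mu = \mu_n$ with $n$ and $k_0$ large. \qed

\section{Tensor powers}\label{secpowers}

In this section we expand the tensor powers $p_k^{\odot n}$. Multiplying expansions of $p$ does not give useful bounds, because the normalized trace norm is not submultiplicative. We show instead that two expansions can be multiplied at a bounded cost if a further copy of $p$ is placed between them. Two elementary lemmas are needed.

\begin{lemma}\label{split}
Let $N \leq d$ be a positive integer, and let $y \in M_d$ satisfy $\|y\| \leq N$ and $\|y\|_1 \leq 1$. Then $y$ is a sum of $N$ contractions of rank at most $\lceil 2d/N \rceil$.
\end{lemma}

\proof Let $y = \sum_j \lambda_j \xi_j \eta_j^*$ be a singular value decomposition. Split the $j$-th term into $\lceil \lambda_j \rceil \leq N$ equal parts. Since $\sum_j \lambda_j \leq d$, there are at most $2d$ parts in total. List them in the order of $j$ and distribute them cyclically into $N$ groups. No group contains two parts with the same $j$, so the sum of each group is a contraction of the required rank. \qed

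\begin{lemma}\label{random}
Let $d \geq 2$, and let $P, Q \in M_d$ be projections of rank at most $r$. A Haar distributed unitary $v \in M_d$ satisfies $\|PvQ\| \leq 9 \sqrt{r/d}$ with probability at least $1 - e^{-r}$.
\end{lemma}

\proof We may assume $s = 20r/d < 1$. The unit spheres in the ranges of $P$ and $Q$ have $1/4$-nets with at most $9^{2r}$ elements. The norm $\|PvQ\|$ is at most twice the maximum of $|\langle \xi, v\eta \rangle|$ over these nets. For fixed unit vectors, the probability that $|\langle \xi, v\eta \rangle|^2 > s$ is $(1 - s)^{d-1} \leq e^{-10r}$. The claim follows from $9^{4r} e^{-10r} \leq e^{-r}$ and $2\sqrt{20} \leq 9$. \qed

For $y, y' \in M$ we denote by $ypy'$ the family in $M$ with entries $(1 \otimes y_k) p_k (1 \otimes y'_k)$.

\begin{prop}\label{sandwich}
Let $y, y' \in M$ satisfy $\|y_k\|_1 \leq 1$ and $\|y'_k\|_1 \leq 1$ for all $k$, and let $\epsilon > 0$. Then $ypy' = \zeta + \zeta'$, where $\zeta$ has a finite expansion over $U$ of weight at most $729$ and $|\zeta'|_U < \epsilon$.
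\end{prop}

\proof Choose a positive integer $N \geq \|y\|, \|y'\|$. Take $\mu$ and $k_0$ from proposition \ref{approx} with $\delta = \epsilon/N^2$. We are free to increase $k_0$, and we assume $d_{k_0} \geq N$. For $k \geq k_0$ put $r_k = \lceil 2d_k/N \rceil \leq 3d_k/N$. Lemma \ref{split} gives decompositions
$$
y_k = \sum_{s = 1}^N y_{s,k}, \qquad y'_k = \sum_{t = 1}^N y'_{t,k}
$$
into contractions of rank at most $r_k$. Choose projections $P_{s,k}$ and $P'_{t,k}$ of rank at most $r_k$ with $y_{s,k} P_{s,k} = y_{s,k}$ and $P'_{t,k} y'_{t,k} = y'_{t,k}$.

There are finitely many triples $(s,t,g)$ with $g$ in the support of $\mu$, and $r_k \rightarrow \infty$. After increasing $k_0$, lemma \ref{random} therefore provides for each $k \geq k_0$ a unitary $v_k \in M_{d_k}$ such that
\begin{equation}\label{flat}
\| \bar{P}_{s,k}\, v_k\, \pi_k(g)\, \bar{P}'_{t,k} \| \leq 9 \sqrt{3/N}
\end{equation}
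for all these triples. For $k < k_0$ we let $y_{s,k}, y'_{t,k}, P_{s,k}, P'_{t,k}$ and $v_k$ be zero. This defines elements $y_s, y'_t, P_s, P'_t, v$ of $U$.

By \eqref{relations} we have
$$
(ypy')^{\geq k_0} = \sum_{s,t = 1}^N (\bar{P}_s v \otimes y_s \bar{v})\, p\, (\bar{P}'_t \otimes y'_t),
$$
where the last legs are multiplied entrywise. If we replace $p$ by $\Delta(\mu)$ on the right hand side, the error $\zeta'$ satisfies $|\zeta'|_U < N^2 \delta = \epsilon$. The family obtained by this replacement has the entries
$$
\sum_{s,t = 1}^N \sum_g \mu(g)\; \bar{P}_s v u_g \bar{P}'_t \otimes y_{s,k}\, \bar{v}_k\, \overline{\pi_k(g)}\, y'_{t,k}.
$$
By \eqref{flat} and its complex conjugate, both legs of each simple tensor have operator norm at most $9\sqrt{3/N}$. In addition, the last leg has rank at most $3d_k/N$. After normalizing the first legs we obtain a finite expansion over $U$ of weight at most
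$$
N^2 \cdot 9\sqrt{3/N} \cdot 9\sqrt{3/N} \cdot \frac{3}{N} = 729.
$$
Its last legs vanish for $k < k_0$.

It remains to treat the finitely many entries with $k < k_0$. The matrices $y_k$ and $y'_k$ are finite absolutely convex combinations of matrices $d_k \xi \eta^*$ with unit vectors $\xi, \eta$. We have
$$
(1 \otimes d_k \xi \eta^*)\, p_k\, (1 \otimes d_k \xi' \eta'^*) = \bar{\eta}\, \bar{\xi}'^* \otimes d_k \xi \eta'^*.
$$
Here the first leg has operator norm one and the last leg has normalized trace norm one. So each of these entries has a finite expansion of weight at most one, with last legs supported at $k$. Adding these expansions to the previous one does not raise the weight above $729$. \qed

The product $\odot$ of families is defined entrywise. For sets $T, S, T'$ we write $T \otimes S \otimes T'$ for the corresponding set of simple tensors.

\begin{prop}\label{glue}
Let $z$ and $z'$ be families with $|z|_T < \alpha$ and $|z'|_{T'} < \alpha'$. Then there is a compact set $S \subset U$ such that
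$$
|z \odot p \odot z'|_{T \otimes S \otimes T'} < 729\, \alpha \alpha'.
$$
\end{prop}

\proof We first prove the estimate with $U$ in place of $S$. By bilinearity and countable subadditivity it suffices to consider finite expansions
$$
z_k = \sum_{i = 1}^m x_i \otimes y_{i,k}, \qquad z'_k = \sum_{j = 1}^{m'} x'_j \otimes y'_{j,k}
$$
of weights $\beta$ and $\beta'$, and to prove the bound $729 \beta \beta'$ for them.

Let $\epsilon > 0$ and put $s_{ik} = \|y_{i,k}\|_1 + \epsilon$ and $s'_{jk} = \|y'_{j,k}\|_1 + \epsilon$. Apply proposition \ref{sandwich} to the elements $(y_{i,k}/s_{ik})_k$ and $(y'_{j,k}/s'_{jk})_k$ of $M$. In the resulting decomposition, multiply the $k$-th last legs by $s_{ik} s'_{jk}$ and place $x_i$ and $x'_j$ on either side of the first legs. Summing over $i$ and $j$ gives $z \odot p \odot z'$. The finite expansions combine to a finite expansion of weight at most
$$
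729 \sup_k \sum_{i,j} s_{ik} s'_{jk} \leq 729 (\beta + m\epsilon)(\beta' + m'\epsilon),
$$
and the remainders contribute at most $mm'(\beta + \epsilon)(\beta' + \epsilon)\epsilon$. Letting $\epsilon \rightarrow 0$ proves the bound.

Thus $z \odot p \odot z'$ is a sum of families with finite expansions over $T \otimes U \otimes T'$ whose weights $\alpha_j$ satisfy $\sum_j \alpha_j < 729 \alpha \alpha'$. Choose $\lambda_j \geq 1$ with $\lambda_j \rightarrow \infty$ and $\sum_j \lambda_j \alpha_j < 729 \alpha \alpha'$. In the $j$-th expansion, divide the finitely many legs taken from $U$ by $\lambda_j$, and multiply the last legs by $\lambda_j$. The rescaled elements of $U$ form a null sequence, and we let $S$ be its closure. \qed

We can now prove the main estimate of the paper.

\begin{theorem}\label{powers}
There is a compact set $\mathcal{S} \subset M$ such that
\begin{equation}\label{mainestimate}
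c_n(p_k) \in d_k \co(\mathcal{S}^{\otimes n})
\end{equation}
for all $n \geq 1$ and all $k \geq 1$.
\end{theorem}

\proof Put $L_r = 2^r - 1$ and $z^{(r)} = p^{\odot L_r}$. This is a family in $M^{\cotimes L_r}$, and
$$
z^{(r+1)} = z^{(r)} \odot p \odot z^{(r)}.
$$
Here $z^{(0)}$ is the family in $\mathbb{C}$ formed by the identity matrices, so that $|z^{(0)}|_{T_0} < 2$ for $T_0 = \{1\}$. By induction, proposition \ref{glue} yields compact sets $S_r \subset U$ such that the sets $T_{r+1} = T_r \otimes S_r \otimes T_r$ satisfy
$$
729\, |z^{(r)}|_{T_r} < 1458^{2^r}
$$
for all $r \geq 0$.

The set $S = \{0\} \cup \bigcup_{j \geq 0} 2^{-j} S_j$ is compact. For $0 \leq j < r$, a tensor in $T_r$ has $2^{r-1-j}$ legs taken from $S_j$. Since $\sum_j j\, 2^{r-1-j} \leq 2^r$, we get $T_r \subset 2^{2^r} \co(S^{\otimes L_r})$. Applying $\Tr$ to the last legs and using $|\Tr(y)| \leq d_k \|y\|_1$, we obtain
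$$
c_{L_r}(p_k) \in 2916^{2^r} d_k \co(S^{\otimes L_r}).
$$

Given $n \geq 1$, choose $r$ with $n < 2^r \leq 2n$. Since $p_k$ is idempotent, $c_n(p_k)$ is obtained from $c_{L_r}(p_k)$ by multiplying $L_r - n$ disjoint pairs of adjacent legs. Hence $\mathcal{S} = 2916^2 (S \cup S \cdot S)$ has the desired property. \qed

\section{Infinite sums of Chern characters}\label{seccycles}

In this section we sum the cycles $\gamma(p_k)$ and determine how the resulting classes behave under a shift.

Let $\sigma$ be the $*$-endomorphism of $M$ for which $\sigma(x)_1 = 0$ and $\sigma(x)_{k+1}$ is the matrix $x_k$ placed in the upper left corner of $M_{d_{k+1}}$. Since $d_{k+1} \leq 4d_k$, we obtain an element $h \in M$ by setting
$$
h_1 = 0, \qquad h_{k+1} = \sqrt{d_{k+1}/d_k}\; \sigma(1)_{k+1}.
$$

Formula \eqref{mainestimate} expresses each $c_n(p_k)$ as the sum of a series in $M^{\cotimes n}$. By lemma \ref{enlarge}, these countably many identities already hold over $M_{\mathcal{S}'}$ for a compact disk $\mathcal{S}' \supset \mathcal{S}$. Let $D \subset M$ be the smallest $\sigma$-invariant $C^*$-subalgebra containing $I$, $h$ and $\mathcal{S}'$. Then $D$ is separable and \eqref{mainestimate} holds in $D^{\cotimes n}$.

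We write $\Tr_k$ for the trace $x \mapsto \Tr(x_k)$ on $D$ and for the associated functional on $HL_0(D)$. Let $V$ be the space of complex sequences $t = (t_k)_{k \geq 1}$ with $\sum_k |t_k| d_k < \infty$.

\begin{prop}\label{cycles}
For every $t \in V$ the degreewise sum
$$
\omega_t = \sum_{k = 1}^\infty t_k\, \gamma(p_k)
$$
is a cycle in $\C(D)$, and $\Tr_k[\omega_t] = t_k$ for all $k$.
\end{prop}

\proof Put $\|t\| = \sum_k |t_k| d_k$. We use \eqref{gamma}, \eqref{mainestimate} and the inequality $(2n)!/n! \leq 4^n n!$. They show that the series converges absolutely in each degree, and that a component with $m$ legs in degree $2n$ lies in $\|t\|\, 4^n n! \co(\mathcal{S}^{\otimes m})$. Hence $\omega_t \in \C(D)$. It is a cycle because $b$ and $B$ are continuous in each degree. Finally, $c_1(p_k)$ is $d_k^{-1}$ times the unit of $M_{d_k}$, which gives the last assertion. \qed

\begin{prop}\label{shift}
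For $t \in V$ let $t' = (0, t_1, t_2, \dots) \in V$. Then $\sigma_*[\omega_t] = [\omega_{t'}]$ in $HL_0(D)$.
\end{prop}

\proof Put $w_1 = 1$ and $w_2 = h$. For $k \geq 2$ the $k$-th entries of $w_1^2$ and $w_2^2$ have trace $d_k$. Hence $p_k (w_j^2 \otimes 1) p_k = p_k$, and
$$
\rho^k: M_2 \rightarrow D \otimes M_{d_k} \otimes M_2, \qquad \rho^k(e_{ij}) = (w_i \otimes 1)\, p_k\, (w_j \otimes 1) \otimes e_{ij}
$$
is a homomorphism. The projection $(h \otimes 1) p_k (h \otimes 1)$ is $p_{k-1}$ with both legs placed in the upper left corner of $M_{d_k}$. Therefore
$$
\rho^k_\natural(\gamma(e_{11})) = \gamma(p_k), \qquad \rho^k_\natural(\gamma(e_{22})) = \sigma_* \gamma(p_{k-1}).
$$

The projections $e_{11}$ and $e_{22}$ are homotopic in $M_2$. So there is a chain $\eta \in \C(M_2)$ with $(B + b)\eta = \gamma(e_{11}) - \gamma(e_{22})$. Write $\eta_n$ as a combination of tensors of matrix units. The absolute values of the coefficients then have sum at most $\lambda^{n+1} \lfloor n/2 \rfloor !$ for some constant $\lambda$.

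The map $\rho^k_\natural$ sends $e_{i_1 j_1} \otimes \cdots \otimes e_{i_m j_m}$ either to zero, or to the tensor obtained from $c_m(p_k)$ by multiplying the $s$-th leg by $w_{i_s}$ on the left and by $w_{j_s}$ on the right, for each $s$. By \eqref{mainestimate} the result lies in $d_k \co(S^{\otimes m})$, where the compact set $S = \bigcup_{i,j} w_i \mathcal{S} w_j \subset D$ does not depend on $k$. It follows that $\sum_{k \geq 2} t'_k\, \rho^k_\natural(\eta)$ belongs to $\C(D)$. Its boundary is $\omega_{t'} - \sigma_* \omega_t$. \qed

\begin{cor}\label{boundary}
Let $e \in M_{d_1} \subset D$ be a minimal projection. Then $\ch[e]$ lies in the image of the map $8 - \sigma_*: HL_0(D) \rightarrow HL_0(D)$.
\end{cor}

\proof The sequence $t_k = 8^{-k}$ belongs to $V$ and satisfies $8t - t' = (1,0,0,\dots)$. Proposition \ref{shift} gives $(8 - \sigma_*)[\omega_t] = [\gamma(p_1)]$. This class is nonzero since $\Tr_1$ takes the value $1$ on it. It comes from $HL_0(M_{d_1})$, which is spanned by $\ch[e]$. Hence it is a nonzero multiple of $\ch[e]$. \qed

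\section{The Chern-Connes character}\label{secchern}

In this section we prove the main theorem and derive some further consequences. Products in $KK$-theory and in local cyclic homology are written from left to right.

\begin{theorem}\label{main}
The Chern-Connes character on the $K$-theory of separable $C^*$-algebras has the following properties.
\begin{itemize}
\item[a)] There are a separable residually finite dimensional $C^*$-algebra $A$ and an element $x \in K_1(A)$ of infinite order such that $\ch(x) = 0$ in $HL_1(A)$.
\item[b)] There is a separable residually finite dimensional $C^*$-algebra $D$ for which the cokernel of $\ch: K_0(D) \otimes \mathbb{C} \rightarrow HL_0(D)$ has uncountable dimension.
\item[c)] There is a separable $C^*$-algebra $N$ such that $K_*(N) = 0$ and $HL_*(N)$ has uncountable dimension.
\end{itemize}
\end{theorem}

\proof Let $D$ be the algebra constructed in section \ref{seccycles}.

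a) Let $A$ consist of all $f \in C([0,1], M_8(D))$ for which there is $a \in D$ with
$$
f(0) = \mathrm{diag}(a, \dots, a), \qquad f(1) = \mathrm{diag}(\sigma(a), 0, \dots, 0).
$$
This algebra is separable and residually finite dimensional. It fits into an extension
$$
0 \rightarrow C_0((0,1), M_8(D)) \rightarrow A \rightarrow D \rightarrow 0,
$$
which has a completely positive splitting given by linear interpolation. We identify the ideal with a suspension of $D$ in $KK$-theory. The class of the extension is then $\pm\theta$, where $\theta = 8 - [\sigma] \in KK_0(D,D)$, and the inclusion of the ideal defines an element $j \in KK_1(D,A)$. By exactness $\theta \cdot j = 0$, and the kernel of $j_*: K_0(D) \rightarrow K_1(A)$ is the image of $8 - \sigma_*$.

Put $x = [e] \cdot j$, with $e$ as in corollary \ref{boundary}. By that corollary, $\ch[e] = \xi \cdot \ch(\theta)$ for some $\xi \in HL_0(D)$. Multiplicativity of the character yields
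$$
\ch(x) = \xi \cdot \ch(\theta) \cdot \ch(j) = \xi \cdot \ch(\theta \cdot j) = 0.
$$

Assume that $mx = 0$ for an integer $m$. Then $m[e] = 8y - \sigma_* y$ for some $y \in K_0(D)$. Let $n_k$ be the image of $y$ in $K_0(M_{d_k}) = \mathbb{Z}$. Comparing ranks gives $8n_1 = m$ and $8n_{k+1} = n_k$ for all $k \geq 1$. Thus $m$ is divisible by every power of $8$, and $m = 0$.

b) By proposition \ref{cycles} the linear map $V \rightarrow HL_0(D)$, $t \mapsto [\omega_t]$, is injective. The space $V$ has uncountable dimension, whereas $K_0(D)$ is countable.

c) There are a separable commutative $C^*$-algebra $D_0$ and an element $\kappa \in KK_0(D_0,D)$ which induces an isomorphism on $K$-theory \cite{RS}. After replacing $D_0$ and $D$ by $KK$-equivalent separable algebras we may represent $\kappa$ by a $*$-homomorphism \cite{Cuntz}. Its mapping cone $N$ has zero $K$-theory. By theorem \ref{known}, the space $HL_0(D_0)$ has countable dimension and the cokernel of $HL_0(D_0) \rightarrow HL_0(D)$ embeds into $HL_1(N)$. The claim now follows from b). \qed

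Examples in the opposite degrees are obtained by suspension. The cycles $\omega_t$ also show that local cyclic homology lacks two formal properties of $K$-theory.

\begin{cor}\label{excision}
The following holds on the category of separable $C^*$-algebras.
\begin{itemize}
\item[a)] The sequence $HL_0(I) \rightarrow HL_0(D) \rightarrow HL_0(D/I)$ is not exact.
\item[b)] The functor $HL_0$ does not commute with inductive limits of sequences.
\item[c)] There is no multiplicative transformation $E_0(A,B) \rightarrow HL_0(A,B)$ on $E$-theory which preserves the classes of $*$-homomorphisms.
\item[d)] The quotient map $D \rightarrow D/I$ has no bounded linear section. Equivalently, the ideal $I$ is not a complemented subspace of $D$.
\end{itemize}
\end{cor}

\proof Fix $t \in V$ with $t_k \neq 0$ for all $k$. The image of $\omega_t$ in $\C(D/I)$ is zero, because this is true for each $\gamma(p_k)$.

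a) The algebra $I$ is $KK$-equivalent to $c_0$. By theorem \ref{known}, the space $HL_0(I)$ is spanned by the characters of minimal projections. Hence only finitely many $\Tr_k$ are nonzero on any of its elements, and $[\omega_t]$ does not come from $HL_0(I)$.

b) The algebra $D/I$ is the inductive limit of the quotients $D/(M_{d_1} \oplus \cdots \oplus M_{d_m})$. The image of $[\omega_t]$ in the local cyclic homology of the $m$-th quotient is detected by $\Tr_{m+1}$, but its image in $HL_0(D/I)$ is zero.

c) The inclusion of $I$ into the mapping cone of $D \rightarrow D/I$ is invertible in $E$-theory \cite{CH}. If it were invertible in local cyclic homology, the exact sequence of the mapping cone would contradict a).

d) This follows from a) and the excision statement in theorem \ref{known}. \qed

We conclude with a direct application of section \ref{secroots}, which makes the connection with the approximation property explicit. Lafforgue and de la Salle proved that the following algebra fails the operator space approximation property \cite{LdlS}.

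\begin{prop}
The reduced $C^*$-algebra of $\Gamma = SL_3(\mathbb{F}_2[t])$ does not have Grothendieck's approximation property.
\end{prop}

\proof Let $A = C^*_r\Gamma$, with canonical unitaries $\lambda_g$ and canonical trace $\tau$. For $f \in \mathbb{C}\Gamma$ put
$$
\beta(f) = \sum_g f(g)\, \lambda_g \otimes \tau(\lambda_g^*\, \cdot\,) \in A \cotimes A^*.
$$
The proof of lemma \ref{abbound}, with the spectral projections of a finite abelian subgroup in $A$, gives $\|\beta(f)\| \leq \|f\|_{\ab}$. By proposition \ref{cauchy} the tensors $\beta(\mu_n)$ converge. Each of them has trace one, and hence so does the limit.

The operator on $A$ defined by $\beta(\mu_n)$ maps $\lambda_g$ to $\mu_n(g) \lambda_g$. Since $\mu_n$ is invariant under a subgroup of order $2^{n+1}$, we have $\mu_n(g) \leq 2^{-n-1}$. Thus the limit is a nonzero element of $A \cotimes A^*$ which defines the zero operator. By Grothendieck's criterion, $A$ does not have the approximation property. \qed

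\end{document}
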